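\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cut}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\begin{document}

\title{Spherical shells maximise the first Robin eigenvalue with negative boundary parameter:
strong coupling in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the conjecture of Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k
that spherical shells take over from the ball as the maximisers of the first Robin eigenvalue
when the boundary parameter is large and negative.
In every dimension, and beyond a threshold depending only on the volume and the dimension,
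a shell is the unique maximiser among all bounded Lipschitz open sets of given volume.
No convexity, symmetry or topological assumption is made.
We also find the asymptotics of the optimal radii and of the optimal eigenvalue.
The trial function is built from a weighted distance function of prescribed mean curvature,
obtained by Perron's method.
\end{abstract}

%---------------------%
\section{Introduction}
%---------------------%

A membrane of given area sounds lowest when it is round,
whether its rim is fixed or elastically supported.
If the boundary attracts instead of repelling,
the natural question is which shape makes the ground-state energy largest.
For strong attraction, it has been known for a decade that the answer is not the ball.
What is it, then?

Let $\Omega\subset\Real^d$, $d\ge2$, be a bounded Lipschitz open set with outward unit normal~$N$.
We denote by $\lambda_1^\alpha(\Omega)$ the lowest eigenvalue of
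\begin{equation}\label{problem}
\left\{
\begin{aligned}
  -\Delta u &=\lambda u && \mbox{in} \quad \Omega \,, \\
  \frac{\partial u}{\partial N} + \alpha \, u &=0 && \mbox{on} \quad \partial\Omega \,.
\end{aligned}
\right.
\end{equation}
For $\alpha>0$ the ball minimises $\lambda_1^\alpha$ at fixed volume,
by the theorems of Bossel~\cite{Bossel} and Daners~\cite{Daners}.
For $\alpha<0$, Bareket~\cite{Bareket} conjectured in 1977 that the disk is the maximiser.
In 2015, Freitas and Krej\v{c}i\v{r}\'{\i}k~\cite{FK} confirmed this for small~$|\alpha|$,
but showed in every dimension that spherical shells
$A_{R_1,R_2}:=B_{R_2}\setminus\overline{B_{R_1}}$ beat the ball as $\alpha\to-\infty$.
Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k~\cite{AFK} then conjectured,
with numerical support in two and three dimensions,
that shells are the actual maximisers for large negative~$\alpha$.

Most of the later progress concerns regimes in which the ball wins.
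Gavitone, Krej\v{c}i\v{r}\'{\i}k and Paoli~\cite{GKP}, whose paper is our starting point,
proved its optimality among convex domains at small coupling in all dimensions.
At fixed perimeter the ball is optimal for every $\alpha<0$:
see \cite{AFK} for the plane, \cite{BFNT} for convex sets,
and the recent paper of Zhao~\cite{Zhao} for the general case.
Closest to the present work, Dai, Sun and Zhang~\cite{DSZ} determined,
with computer assistance, the exact coupling at which the disk ceases to be optimal in the plane.
An annulus ties with the disk at that coupling,
but their theorem does not identify the maximiser beyond it.
For arbitrary~$\alpha$, Bucur and Cito~\cite{BC} proved that a maximiser exists in a relaxed class of sets.

In this paper we identify the maximiser at strong coupling, in every dimension.
Below, $\Sph$ is the unit sphere of~$\Real^d$,
and $f\sim g$ means that $f/g\to1$.

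\begin{Theorem}\label{Thm.main}
For every $d\ge2$ there is a constant $C_d>0$ with the following property.
If $V>0$ and $\alpha\le-C_d\,V^{-1/d}$,
there exists a spherical shell $A_{R_1,R_2}$ of volume~$V$ such that
\begin{equation}
  \lambda_1^\alpha(\Omega)\le\lambda_1^\alpha(A_{R_1,R_2})
\end{equation}
for every bounded Lipschitz open set $\Omega\subset\Real^d$ of volume~$V$.
Equality holds only if $\Omega$ is a translate of $A_{R_1,R_2}$.
Moreover, for fixed~$V$ and $\alpha\to-\infty$,
\begin{equation}\label{asymptotics}
  R_2\sim\left(\frac{(d-1)\,V\,|\alpha|}{d\,|\Sph|\log|\alpha|}\right)^{\frac1{d-1}},
  \qquad
  R_2-R_1\sim\frac{d}{d-1}\,\frac{\log|\alpha|}{|\alpha|}\,,
  \qquad
  \lambda_1^\alpha(A_{R_1,R_2})+\alpha^2\sim\frac{d-1}{R_2}\,\alpha\,.
\end{equation}
\end{Theorem}

In three dimensions, for instance, the maximum is
$-\alpha^2-(1+o(1))\sqrt{24\pi|\alpha|\log|\alpha|/V}$,
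whereas the ball of radius~$R$ gives $-\alpha^2-(1+o(1))\,2|\alpha|/R$.
We do not compute~$C_d$, and we do not treat the intermediate couplings
at which the transition from the ball to the shell takes place.

The optimal shell changes with~$\alpha$ and degenerates in the limit.
The theorem is therefore out of reach of the strong-coupling expansions for a fixed domain,
such as those of~\cite{PP}.
We deduce it by scaling from the following statement, in which the eigenvalue is fixed and the volume is free.

\begin{Lemma}\label{Lem.main}
Let $d\ge2$ and $\beta=1-\eps$, where $\eps>0$ is small enough, depending only on~$d$.
There is a spherical shell~$A_\eps$ with $\lambda_1^{-\beta}(A_\eps)=-1$ such that,
for every non-empty bounded Lipschitz open set $\Omega\subset\Real^d$,
\[
  \lambda_1^{-\beta}(\Omega)\ge-1
  \qquad\Longrightarrow\qquad
  |\Omega|\ge|A_\eps|\,,
\]
with equality only for translates of~$A_\eps$.
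\end{Lemma}

The method of parallel coordinates~\cite{PW,FK,GKP} uses trial functions
that depend only on the distance to the outer boundary.
It leads to a shell with a Neumann condition on the inner sphere, and so it cannot give this lemma.
We replace the distance by a function~$g$ with $|\nabla g|=1$ whose boundary values are not constant.
They are chosen so that the mean curvature of the level sets of~$g$ at~$\partial\Omega$
is a prescribed function of~$g$.
This curvature controls both the rays of~$g$ that run into~$\Omega$, which carry the energy,
and the rays that run out of~$\Omega$, which sweep out volume.
The convex envelope of~$g$ then detects an outer face of~$\Omega$,
and the volume swept out behind that face detects an inner one.

Several ingredients are borrowed.
Measuring the energy relative to a constant function goes back to~\cite{PW,FK};
see also the obstacle problem in~\cite{DSZ}.
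Perron's method for viscosity solutions is due to Ishii~\cite{Ishii}.
The Jacobian bounds along rays are those of Heintze and Karcher~\cite{HK}.
The use of the Gauss map on a contact set follows Almgren~\cite{Almgren}
and the Alexandrov--Bakelman--Pucci method of Cabr\'e~\cite{Cabre} and Brendle~\cite{Brendle}.

Section~\ref{Sec.pre} collects the geometric tools and the analysis of the radial problem.
Lemma~\ref{Lem.main} and Theorem~\ref{Thm.main} are proved in Section~\ref{Sec.proofs}.

%-----------------------%
\section{Preliminaries}\label{Sec.pre}
%-----------------------%

Throughout the paper,
\[
  n:=d-1\,,\qquad \beta:=1-\eps\,,\qquad \Lambda:=\log(1/\eps)\,,\qquad M:=d\Lambda\,,
  \qquad \cut{t}:=\min\{1,t^2\}\,,
\]
and $t_\pm:=\max\{\pm t,0\}$.
The positive constants $c,C$ depend only on~$d$, and $\eps$ is small in terms of~$d$.
We write $O^*(f)$ for a quantity bounded in modulus by $C\Lambda^Cf$.
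Integrals over hypersurfaces are taken with respect to~$\mathcal H^n$.

\subsection{Elements of convex analysis}

A locally semiconvex or semiconcave function is twice differentiable almost everywhere,
and its gradient is differentiable at those points (Alexandrov's theorem, see~\cite{EG}).
A continuous function~$h$ on~$\Sph$ is the support function of a compact convex set
if and only if $\nabla^2h+hI$ is a non-negative matrix-valued measure.
The determinant of the density of this measure
is the density of the absolutely continuous part of the surface area measure,
and the surface area measure determines a convex body up to translation~\cite{Schneider}.

We shall use the area formula in the following form.

\begin{Lemma}\label{Lem.rays}
Let $f$ be locally semiconvex or semiconcave, with $|\nabla f|=1$ almost everywhere.
Let $P$ be a Borel subset of a level set of~$f$ on which~$f$ is twice differentiable,
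and put $e:=\nabla f$ and $B:=D^2f|_{e^\perp}$.
Let $t:P\to\Real$ be a Borel function such that $y(p):=p+t(p)e(p)\in\partial\Omega$
and $\det(I+tB)>0$. Then, for every Borel function $F\ge0$,
\[
  \int_P F\,\det(I+tB)=\int_{\partial\Omega}\ \sum_{p\,:\,y(p)=y}F(p)\,|e(p)\cdot N(y)|\,.
\]
\end{Lemma}

\begin{proof}
At $(p,t(p))$, the map $(p,t)\mapsto p+te(p)$ has, relative to $P\times\Real$,
the invertible differential $(\xi,s)\mapsto(I+tB)\xi+se$.
Hence the graph of~$t$ splits into countably many Borel pieces on which this map is bi-Lipschitz.
On the image of each piece, $y\mapsto p$ is Lipschitz,
with tangential Jacobian $|e\cdot N|/\det(I+tB)$ almost everywhere.
Apply the area formula to these maps and sum.
\end{proof}

In particular, the rays that end in a null subset of~$\partial\Omega$ start from a null subset of~$P$.

\subsection{Spherical shells}

Let $\rho=n(1+x)/(2\eps)$ with $x\in[\Lambda^{-2},1]$.
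Let $W$ solve $W''+nW'/r=W$ with $W(\rho)=1$ and $W'(\rho)=0$.
The two profiles $U_\pm(s):=W(\rho\pm s)$, $s\in[0,M]$, satisfy
\begin{equation}\label{profile}
  U_\pm''+k_\pm U_\pm'=U_\pm\,,\qquad k_\pm(s):=\pm\frac{n}{\rho\pm s}=O(\eps)\,.
\end{equation}
Linearising the Riccati equation for $U_\pm'/U_\pm$ about $\tanh s$, we get
\begin{equation}\label{Riccati}
  \frac{U_\pm'}{U_\pm}=\tanh s-\frac{k_\pm}2\tanh^2s+O^*(\eps^2)\,,
  \qquad U_\pm=(1+O^*(\eps))\cosh s\,.
\end{equation}
The same equation shows that the errors keep their size under differentiation in~$s$.

Define $a,b$ by $U_+'(a)=\beta U_+(a)$ and $U_-'(b)=\beta U_-(b)$, and put
\[
  R_2:=\rho+a\,,\qquad R_1:=\rho-b\,,\qquad H_+:=n/R_2\,,\qquad H_-:=-n/R_1\,.
\]
By~\eqref{Riccati}, $a$ and~$b$ exist and
\begin{equation}\label{ab}
  4e^{-2a}=2\eps-H_++O^*(\eps^2)\,,\qquad 4e^{-2b}=2\eps-H_-+O^*(\eps^2)\,.
\end{equation}
They are unique and smooth in $(\rho,\eps)$,
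because $(U_\pm'/U_\pm)'=1-\beta^2-\beta H_\pm>0$ at any such point.
The positive function $W(|\cdot|)$ satisfies the Robin condition on both spheres,
so $\lambda_1^{-\beta}(A_{R_1,R_2})=-1$.
From now on, $x$ is chosen to minimise $|A_{R_1,R_2}|$.
We call the resulting shell~$A_\eps$ and its volume~$V_\eps$.

\begin{Proposition}\label{Prop.shell}
The volume $V_\eps$ is continuous in~$\eps$. As $\eps\to0$,
\[
  V_\eps\sim|\Sph|\Big(\frac n{2\eps}\Big)^n\Lambda\,,\qquad
  H_\pm\sim\pm2\eps\,,\qquad e^{-2a}\sim\frac{\eps}{4n\Lambda}\,,\qquad e^{-2b}\sim\eps\,.
\]
Moreover, the numbers
$\Theta_+:=U_+(a)^2(1-\beta^2-\beta H_+)$ and $\Theta_-:=U_-(b)^2(1-\beta^2-\beta H_-)$
are equal.
\end{Proposition}

\begin{proof}
Continuity is clear. By~\eqref{ab},
\[
  |A_{R_1,R_2}|=|\Sph|\Big(\frac n{2\eps}\Big)^n(1+x)^n
  \Big(\Lambda+\frac12\log\frac{4(1+x)^2}{x(2+x)}\Big)(1+O^*(\eps))\,.
\]
Comparison with $x=1/\Lambda$ shows that a minimiser satisfies $x=O(\Lambda^{-1}\log\Lambda)$.
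In that range, the product of the last three factors is
$\Lambda+\frac12\log(2\Lambda)+nx\Lambda-\frac12\log(x\Lambda)+o(1)$.
Hence $x\Lambda\to1/(2n)$, which gives the asymptotics and shows that the minimum is interior.

Let a dot denote the derivative in~$\rho$.
The Wronskian $r^n(W\dot W'-W'\dot W)$ is independent of~$r$ and equals $-\rho^n$ at $r=\rho$.
Differentiating the boundary conditions, we see that it also equals
$-R_2^n\Theta_+\dot R_2$ and $-R_1^n\Theta_-\dot R_1$.
Thus the derivative of the volume is $|\Sph|\rho^n(\Theta_+^{-1}-\Theta_-^{-1})$, and it vanishes.
\end{proof}

\subsection{Two one-dimensional inequalities}

Put $J_k(t):=(1-kt/n)_+^n$ and $E_\pm:=U_\pm'^2+U_\pm^2-1$.
The contribution of a ray that starts at height $w\in[0,M]$ with mean curvature~$k$ will be measured by
\[
  L_\pm(w,k):=\beta U_\pm(w)^2-\int_0^wE_\pm(w-t)\,J_k(t)\,\der t\,,
  \qquad |k|\le\Lambda^4\eps\,.
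\]
Integrating by parts and using~\eqref{profile}, we find
\[
  L_\pm=U_\pm(\beta U_\pm-U_\pm')(w)+\int_0^wJ_k
  +\int_0^w(U_\pm U_\pm')(w-t)\Big(\frac{k}{1-kt/n}-k_\pm(w-t)\Big)J_k(t)\,\der t\,.
\]
By~\eqref{Riccati}, it follows that
\begin{equation}\label{L}
  L_\pm(w,k)=w+\frac{1+e^{-2w}}2-\frac{2\eps-k}8\,e^{2w}+O^*(\eps+\eps^2e^{2w})\,,
\end{equation}
and the error keeps its size under the derivatives $\partial_w$ and $\eps\partial_k$.
At the points $(a,H_+)$ and $(b,H_-)$, respectively,
the last integral vanishes, and $E_\pm'(w-t)J_k(t)=-2\partial_t[U_\pm'(w-t)^2J_k(t)]$.
Therefore
\begin{equation}\label{Lmodel}
  L_+(a,H_+)=\int_0^aJ_{H_+}\,,\qquad L_-(b,H_-)=\int_0^bJ_{H_-}\,,\qquad
  \partial_wL_+(a,H_+)=\partial_wL_-(b,H_-)=0\,.
\end{equation}

We now prescribe the curvature.
Let $H_0(w):=h_\infty-\gamma e^{-2w}$ be determined by $H_0(a)=H_+$ and $H_0(b)=H_-$.
By~\eqref{ab}, $\gamma=4+O^*(\eps)$ and $h_\infty=2\eps+O^*(\eps^2)$.
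With $w_1:=a+\log\Lambda$, define
\[
  H(w):=\max\{H_0(w),-\Lambda^4\eps\}+\eps\min\{1,(w-w_1)_+\}\,,\qquad w\in[-1,M]\,.
\]
This function is continuous, non-decreasing and at most~$4\eps$.
We call $\{H=H_0\}$ the \emph{regular range};
it is an interval of the form $[\,b-2\log\Lambda+O(1),\,w_1]$.

Let $U:=U_-$ on $[0,M]$ and $U(s):=\cos(s/2)$ on $[-1,0]$, so that $U\in C^{1,1}$.
Put $F_\pm(w):=L_\pm(w,H(w))$ for $w\ge0$, and $F_-(w):=\beta U(w)^2$ for $w<0$.
By~\eqref{L}, $F_\pm(w)=w+O^*(\eps)$ in the $C^2$ sense on the regular range, and
\begin{equation}\label{F}
  F_\pm(w)\ge w+\tfrac12e^{-2w}+c\,\eps e^{2w}\min\{1,(w-w_1)_+\}-O^*(\eps)
  \qquad\mbox{on }[0,M]\,.
\end{equation}
In particular, $F_\pm\ge c$ everywhere.

Next we choose some multipliers.
Take $\ell,\mu>0$ such that, with $\mu':=\mu\,(1-\ell/R_1)^n$, the functions
\begin{equation}\label{tangent}
  k\mapsto L_-(b,k)\qquad\mbox{and}\qquad k\mapsto\mu\int_0^\ell J_k(-s)\,\der s+\mu'(b+1)
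\end{equation}
have the same value and the same derivative at $k=H_-$.
For $\ell$ of order $1/(\eps\Lambda)$, these conditions read
$\mu\ell\sim\Lambda/2$ and $\mu\ell^2/2\sim1/(8\eps)$.
By the intermediate value theorem applied to their quotient, they have a solution with
\[
  \ell\sim\frac1{2\eps\Lambda}\,,\qquad \mu\sim\mu'\sim\eps\Lambda^2\,.
\]
Put $\sigma:=\ell+b$ and $\kappa:=\mu-\mu'+\mu'(b+1)n/R_1$, so that $0<\kappa=O^*(\eps)$.
Finally, define
\begin{align*}
  Y(w)&:=\int_0^{\sigma-w}J_{H(w)}(-s)\,\der s\,,\\
  G(k,T,w')&:=\mu\int_T^{T+\sigma-w'}J_k+\kappa\int_0^TJ_k+\mu'(w'+1)J_k(T)\,,\\
  \Phi_-(w)&:=F_-(w)-\mu Y(w)-\mu'(w+1)\,,\\
  \Phi_+(w)&:=F_+(w)+G(H(w),a+b,b)-\mathcal C\,(H(w)/n)^n\,,
  \qquad \mathcal C:=(1+\kappa)V_\eps/|\Sph|\,.
\end{align*}
The choice of $\mu'$ and~$\kappa$ makes $\partial_{w'}G$ and $\partial_TG$ vanish at $(H_+,a+b,b)$.

\begin{Proposition}\label{Prop.1D}
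Let $w,w'\in[-1,M]$ and $T\in[0,\Lambda^4]$. Then
\begin{itemize}
\item[\emph{(i)}]
$\Phi_-(w)\ge c\cut{w-b}$, and $\Phi_-(w)\ge c\,\eps e^{2w}$ if $w\ge w_1+1$;
\item[\emph{(ii)}]
if $H(w)>0$,
\[
  F_+(w)+G(H(w),T,w')\ge\mathcal C\,(H(w)/n)^n+c\cut{w-a}
  -O^*(\eps^2)\big((T-a-b)^2+(w'-b)^2\big)\,.
\]
\end{itemize}
\end{Proposition}

\begin{proof}
(i) By~\eqref{Lmodel} and the choice of $\ell,\mu,\mu'$, we have $\Phi_-(b)=\Phi_-'(b)=0$.
Write $w=b+x$ and $f(y):=\int_0^1(1+ys/n)_+^n\,\der s$, so that $f'(0)=\frac12$.
Then $\mu Y(w)=\mu\ell f(H(w)\ell)+O^*(\eps)$ and $H_-\ell\to0$.
On the regular range,
\[
  (H(w)-H_-)\,\ell=(2+o(1))\,\Lambda^{-1}(1-e^{-2x})\,.
\]
Hence $\Phi_-(b+x)$ converges in $C^2_{\rm loc}$ to the strictly convex function $x-\frac12(1-e^{-2x})$.
This proves the claim for $|x|\le X$, for any fixed~$X$, which we take large.

For $x\ge X$, the term $\mu Y$ exceeds $\mu Y(b)$ by at most $C\mu\ell^2\eps\le C$,
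and~\eqref{F} gives both bounds.
For $x\le-X$ in the regular range,
$\Phi_-\ge x-o(1)+c\min\{\Lambda,e^{-2x}-1\}\ge1$, because $|x|\le2\log\Lambda+C$.
Below the regular range, $\mu Y\le C\mu/(\Lambda^4\eps)=o(1)$, while $F_-\ge c$.

(ii) We first show that $\Phi_+(a)=\Phi_+'(a)=0$. Consider
\begin{align*}
  \Xi(p,q)&:=p^n\big[L_+(a,n/p)+G(n/p,p-q,b)\big]\\
  &\phantom{:}=p^nL_+(a,n/p)+q^n\Big[\mu\int_0^\ell J_{-n/q}(-s)\,\der s+\mu'(b+1)\Big]
  +\kappa\,\frac{p^d-q^d}{d}\,.
\end{align*}
By the tangency in~\eqref{tangent},
the middle term agrees with $q^nL_-(b,-n/q)$ to first order at $q=R_1$.
So~\eqref{Lmodel} gives $\Xi(R_2,R_1)=\mathcal C$.

Now $p^nL_+(w,n/p)=\beta U_+(w)^2p^n-\int_0^wE_+(s)(p-w+s)^n\,\der s$.
Since $\partial_wL_+=0$, its $p$-derivative at $(a,R_2)$ may be computed with $p-w$ fixed,
and it equals $(1-\Theta_+)R_2^n$.
The inner term is treated in the same way. Thus, at $(R_2,R_1)$,
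\[
  \partial_p\Xi=(1+\kappa-\Theta_+)R_2^n\,,\qquad \partial_q\Xi=-(1+\kappa-\Theta_-)R_1^n\,.
\]
The second derivative vanishes because $\partial_TG=0$.
The first then vanishes because $\Theta_+=\Theta_-$.
Together with $\partial_wL_+=0$, this gives $\Phi_+(a)=\Phi_+'(a)=0$.

Write $w=a+x$. We have $\mathcal C(H_+/n)^n\sim\Lambda$,
$\eps|\partial_kG|+\eps^2|\partial_k^2G|\le C$ and, on the regular range,
\[
  H(w)/H_+=1+(1+o(1))(2n\Lambda)^{-1}(1-e^{-2x})\,.
\]
So $\Phi_+(a+x)$ also converges in $C^2_{\rm loc}$ to $x-\frac12(1-e^{-2x})$.
For $x\le-X$ with $H(w)>0$, we get $\Phi_+\ge x-o(1)+c(e^{-2x}-1)\ge1$.
For $x\ge X$, the two curvature terms lose at most $C+C\Lambda\min\{1,(w-w_1)_+\}$.
This is dominated by the gain in~\eqref{F}, as $\eps e^{2w_1}\ge c\Lambda^3$.
Hence $\Phi_+(w)\ge c\cut{w-a}$.

Finally, the second derivatives of~$G$ in $(T,w')$ are $O^*(\eps^2)$,
the mixed derivatives $\partial_k\partial_TG$ and $\partial_k\partial_{w'}G$ are $O^*(1)$,
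and $|H(w)-H_+|^2\le C\eps^2\cut{w-a}$.
Taylor's formula and Young's inequality complete the proof.
\end{proof}

%----------------%
\section{Proofs}\label{Sec.proofs}
%----------------%

\subsection{Proof of Lemma~\ref{Lem.main}}

Assume that $|\Omega|\le V_\eps$ and that $\lambda_1^{-\beta}(\Omega)\ge-1$, that is,
\begin{equation}\label{Q}
  Q[u]:=\int_\Omega\big(|\nabla u|^2+u^2\big)-\beta\int_{\partial\Omega}u^2\ge0
  \qquad\mbox{for all } u\in W^{1,2}(\Omega)\,.
\end{equation}
We must show that $\Omega$ is a translate of~$A_\eps$.

\medskip\noindent
\fbox{Step 1. A maximal subsolution.}
Let $\mathcal P$ be the family of $1$-Lipschitz functions $g:\overline\Omega\to[-1,M]$
with the following property.
Whenever $g(x)>-1$ and a $C^2$ function~$q$ touches~$g$ from above at $x\in\Omega$,
the vector $e:=\nabla q(x)$ has unit length and
\begin{equation}\label{sub}
  g(x+te)=g(x)+t\,,\qquad 1+t\gamma_i>0\,,\qquad
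  \sum_{i=1}^n\frac{\gamma_i}{1+t\gamma_i}\ge H(g(x)+t)\,.
\end{equation}
Here $t>0$ is the first time at which $x+te\in\partial\Omega$,
and $\gamma_1,\dots,\gamma_n$ are the eigenvalues of $D^2q(x)$ on~$e^\perp$.
The sum is the mean curvature of the level set of~$q$ after parallel transport to the boundary.

The constant $-1$ belongs to~$\mathcal P$, and $\mathcal P$ is closed under taking maxima.
It is also closed under uniform limits.
Indeed, make the touching strict by adding $|\cdot-x|^4$, and use nearby touching points of the approximating functions.
The conditions~\eqref{sub} persist when~$t$ is decreased,
and the exit time is lower semicontinuous in $(x,e)$.
So the limit satisfies them, with $1+t'\gamma_i\ge0$, for every $t'<t$.
Now let $t'\to t$; the last inequality prevents $1+t\gamma_i$ from vanishing.
By equicontinuity, $\mathcal P$ therefore has a largest element, which we call~$g$.

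Put $w:=g|_{\partial\Omega}$.
At almost every $y\in\partial\Omega$, the tangential gradient $\nabla_Tw$ exists, and we define
\[
  e(y):=\nabla_Tw+\cos\theta\,N\,,\qquad \cos\theta:=\sqrt{1-|\nabla_Tw|^2}\,.
\]
Let $\tau(y)\ge0$ be the length of the longest open segment $\{y-te(y):0<t<\tau\}$
that lies in~$\Omega$ and on which $g=w(y)-t$.
We call this segment the \emph{needle} of~$y$, and we denote its final height by $w_*:=w-\tau\ge-1$.

\medskip\noindent
\fbox{Step 2. Inward rays.}
The points at which~$g$ can be touched from above are dense.
Hence $g(x)=\max_{y\in\partial\Omega}(w(y)-|x-y|)$ on $\Omega\cap\{g>-1\}$,
and $g$ is locally semiconvex there.
At a point~$x$ of twice differentiability,
\eqref{sub} holds with $e=\nabla g(x)$ and with the eigenvalues of $D^2g(x)$.
We call $y(x):=x+te$ the \emph{foot} of~$x$.
The numbers $k_i:=\gamma_i/(1+t\gamma_i)$ satisfy $\sum k_i\ge H(w(y))$.
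So the arithmetic--geometric mean inequality gives
\[
  \prod_i(1+t\gamma_i)^{-1}=\prod_i(1-tk_i)\le J_{H(w(y))}(t)\,.
\]
The function $w-|\cdot-x|$ is maximal at~$y$, and the segment from~$x$ to~$y$ lies in~$\Omega$.
Thus $e=e(y)$ whenever the latter is defined.
By Lemma~\ref{Lem.rays} and the coarea formula, for every Borel function $f\ge0$,
\begin{equation}\label{in}
  \int_{\Omega\cap\{g>-1\}}f(x,y(x))\,\der x
  \le\int_{\partial\Omega}\cos\theta\int_0^{\tau}f(y-te,y)\,J_{H(w)}(t)\,\der t\,.
\end{equation}
Note that $J_{H(w)}=1+O^*(\eps)$ along needles.

We claim that $g<M$ on~$\overline\Omega$.
The Sobolev inequality for $v^2\mathbf 1_\Omega\in BV(\Real^d)$, combined with~\eqref{Q}, gives
$\|v\|_{L^{2d/n}(\Omega)}\le C\|v\|_{W^{1,2}(\Omega)}$.
For $x\in\Omega$ and $r\le1$, cut-off functions then show that $V_r:=|\Omega\cap B_r(x)|$ satisfies
$V_{r/2}^{n/d}\le Cr^{-2}V_r$.
If $V_1$ were smaller than a dimensional constant,
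iteration would make $V_r$ decay faster than any power of~$r$, which is absurd.
Hence $V_1\ge c$.

On the other hand, $U'^2+U^2-1\le0$ on $[-1,0]$, so \eqref{Q} and~\eqref{in} yield
$|\Omega|\ge|\Omega|-Q[U(g)]\ge\int_{\partial\Omega}F_-(w)$.
By~\eqref{in} and~\eqref{F},
\[
  \int_{\Omega\cap\{g\ge w_1+1\}}e^{2g}\le C\int_{\partial\Omega\cap\{w\ge w_1+1\}}e^{2w}
  \le C\,|\Omega|/\eps\le C\Lambda\eps^{-d}\,.
\]
If $g$ reached the value~$M$, the left-hand side would be at least $c\,\eps^{-2d}$. This proves the claim.

\medskip\noindent
\fbox{Step 3. Outward rays.}
Extend $g$ to~$\Real^d$ by $g(z):=\min_{y\in\overline\Omega}(g(y)+|z-y|)$.
This is the largest $1$-Lipschitz extension, and it is locally semiconcave outside~$\overline\Omega$.
Suppose that a smooth function~$q$ touches~$g$ from below at $z\notin\overline\Omega$.
Then $g$ is differentiable at~$z$, and all minimisers lie on the half-line from~$z$ in the direction $-e$,
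where $e:=\nabla q(z)$.
Let $y=z-se$ be the nearest one, the \emph{foot} of~$z$.
The segment $(y,z]$ does not meet~$\overline\Omega$.
We claim that the eigenvalues~$\gamma_i$ of $D^2q(z)$ on~$e^\perp$ satisfy
\begin{equation}\label{super}
  s\gamma_i<1\,,\qquad \sum_{i=1}^n\frac{\gamma_i}{1-s\gamma_i}\le H(w(y))\,.
\end{equation}

It suffices to prove this after subtracting a small multiple of $|\cdot-z|^2$ from~$q$.
The touching is then strict, and $s'\gamma_i<1$ for every minimiser $z-s'e$,
because the corresponding cone touches~$g$ from above at~$z$.
Suppose that the second inequality fails.
For a small closed disk $\mathcal D\subset z+e^\perp$ centred at~$z$, put
\[
  f(x):=\max_{z'\in\mathcal D}\big(q(z')-|x-z'|\big)\,.
\]
Then $f\le g$ on~$\overline\Omega$, with equality exactly at the minimisers $z-s'e$, $s'\ge s$.
At these points the maximum is attained only at $z'=z$, and it is non-degenerate.
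So $f$ is smooth near them, $|\nabla f|=1$, and
\[
  \Delta f(z-s'e)=\sum_i\frac{\gamma_i}{1-s'\gamma_i}>H(w(y))\ge H(f(z-s'e))\,.
\]
For small $\delta>0$, therefore, $f$ is smooth and $\Delta f>H(f+\delta)$
near the set $\overline\Omega\cap\{f+\delta\ge g\}$.

Take $x\in\Omega$ in this set, and follow the ray from~$x$ towards its maximiser $z'\notin\overline\Omega$.
Along the ray, $f$ grows at unit speed, so the ray stays in the set until it meets~$\partial\Omega$ at some point~$x'$.
The sum in~\eqref{sub}, computed for~$f$ at~$x$, equals $\Delta f(x')$,
and it can only be larger for a function touching~$f$ from above.
Since $g<M$, we conclude that $\max\{g,f+\delta\}\in\mathcal P$ for small~$\delta$.
This contradicts the maximality of~$g$ at~$y$, and \eqref{super} is proved.

Arguing as in Step~2, we find that $\nabla g(z)=e(y(z))$ for almost every $z\notin\overline\Omega$, and that
\begin{equation}\label{out}
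  \int_{\Real^d\setminus\overline\Omega}f(z,y(z))\,\mathbf 1_{\{g<\sigma\}}\,\der z
  \le\int_{\partial\Omega}\cos\theta\int_0^{\sigma-w}f(y+se,y)\,J_{H(w)}(-s)\,\der s
\end{equation}
for every Borel function $f\ge0$.

\medskip\noindent
\fbox{Step 4. The convex envelope.}
Define
\[
  h(\omega):=\max_{y\in\overline\Omega}\big(y\cdot\omega-g(y)\big)\,,\qquad
  \varphi(x):=\max_{\omega\in\Sph}\big(x\cdot\omega-h(\omega)\big)\le g(x)\,.
\]
The function $h+M$ is the support function of the convex hull of the balls $B_{M-g(y)}(y)$.
At a point~$\omega$ where $h$ is twice differentiable,
let $y(\omega)\in\partial\Omega$ be the maximiser with the largest value of $y\cdot\omega$.
Write $w=w(y(\omega))$ and $r(\omega):=\nabla^2h+(h+w)I\ge0$.

The point $z=y(\omega)+s\omega$, $s>0$, lies outside~$\overline\Omega$ and has foot $y(\omega)$.
Let $\tilde h$ be smooth and touch~$h$ from above at~$\omega$, with Hessian $\nabla^2h+\delta I$.
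Then $x\mapsto\max_{\omega'}(x\cdot\omega'-\tilde h(\omega'))$, with $\omega'$ near~$\omega$,
touches~$g$ from below at~$z$, and its Hessian on $\omega^\perp$ is $(r+s+\delta)^{-1}$.
So~\eqref{super} gives
\begin{equation}\label{Gauss}
  r>0\,,\qquad \tr r^{-1}\le H(w)\le4\eps\,.
\end{equation}
In particular, $H(w)>0$ and $w>b$ at these points.

The singular part of $\nabla^2h$ is non-negative, so \eqref{Gauss} shows that
$h-1/(5\eps)$ is the support function of a compact convex set~$K$.
Thus $\varphi=\mathrm{dist}(\cdot,K)-1/(5\eps)$ outside~$K$.
On $\{\varphi>-1/(10\eps)\}$, the unit field $\nu:=\nabla\varphi$ is $C\eps$-Lipschitz.
This region is foliated by the \emph{normal lines} $s\mapsto\xi+s\nu(\xi)$, where $\xi\in\Sigma:=\{\varphi=0\}$.
On them $\varphi=s$, and the Jacobian is $j=1+O(\eps|s|)$.
We shall only go down to depths of order
\[
  S:=8\ell=o(1/\eps)\,.
\]

The line through $y(\omega)$ in the direction~$\omega$ is a normal line, which we call a \emph{contact line}.
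At the point $y(\omega)-t\omega$ we have $\varphi=w-t$, and the volume element is $\det(r-t)\,\der\omega\,\der t$.
Let $\Gamma$ be the set of the points $y(\omega)$, and put $\Gamma':=\partial\Omega\setminus\Gamma$.
As in Step~2, $e(y(\omega))=\omega$ almost everywhere, so the needle of $y(\omega)$ lies on its contact line, and $g=\varphi$ on it.
Lemma~\ref{Lem.rays}, applied to~$\varphi$ on~$\Sigma$, gives
\begin{equation}\label{dm}
  \int_\Gamma f\cos\theta=\int_\Sph f(y(\omega))\,\der m\,,\qquad \der m:=\det r\,\der\omega\,.
\end{equation}
On the contact lines, $\der m$ is comparable with the surface measure of~$\Sigma$.

Put $\varrho(\omega):=n/H(w)$.
The function $k\mapsto\log(1/k-t)$ is convex and decreasing for $0<kt<\frac12$.
Hence~\eqref{Gauss} implies
\begin{equation}\label{det}
  \det(r-t)\ge(\varrho-t)^n=\varrho^nJ_{H(w)}(t)\,,\qquad 0\le t\le S\,.
\end{equation}
We measure the deviation from the outer sphere of~$A_\eps$ by
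\[
  \eta(\omega):=1-\frac{\varrho^n}{\det r}+\cut{w-a}\ \ge0\,.
\]

\medskip\noindent
\fbox{Step 5. The trial function.}
Let $Z:=U_+-U_-$ on $[0,M]$ and $Z:=0$ on $(-\infty,0]$.
By~\eqref{profile}, $|Z(s)|+|Z'(s)|\le O^*(\eps)\,e^s\cut s$. We take
\[
  u:=U(g)+Z(\varphi)\,.
\]
Since $\varphi\le g$, the density $\mathcal E:=|\nabla u|^2+u^2-1$ is non-negative where $g>0$,
and at most $-cg^2$ where $g\le0$.
With $\tau':=\min\{\tau,w_+\}$ and $J:=J_{H(w)}$, inequality~\eqref{in} gives
\begin{equation}\label{start}
  |\Omega|-Q[u]\ge c\int_\Omega g_-^2+\int_{\partial\Omega}\mathcal V\,,\qquad
  \mathcal V(y):=\beta u(y)^2-\cos\theta\int_0^{\tau'}\mathcal E(y-te)\,J(t)\,\der t\,.
\end{equation}
On the needles of~$\Gamma$ we have $u=U_+(g)$ for $g\ge0$. Therefore
\begin{equation}\label{onGamma}
  \mathcal V\ge\cos\theta\,F_+(w)+c\,(1-\cos\theta)\qquad\mbox{on }\Gamma\,.
\end{equation}

For a unit vector~$e$, let $\psi(z,e):=\frac12\big(1+(e\cdot\nu(z))_-\big)$ if $\varphi(z)>-S$,
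and $\psi(z,e):=0$ otherwise.
We claim that, almost everywhere on~$\Gamma'$,
\begin{equation}\label{offGamma}
  \mathcal V\ge\mu\cos\theta\int_0^{\sigma-w}\psi(y+se,e)\,J(-s)\,\der s+\mu'(w+1)+c\,\mathcal R\,,
\end{equation}
where
\[
  \mathcal R(y):=|N-e|^2+\cut{w-b}+\min\{1,(w_*)_+^3\}+|e+\nu(y)|^2\,\mathbf 1_{\{\varphi(y)>-2S\}}\,.
\]

First observe that $\nu$ is constant on normal lines.
So, if $\varphi(y)>-2S$ and $|s|\le S$,
\begin{equation}\label{parallel}
  |\nu(y+se)-\nu(y)|=|\nu(y+se)-\nu(y-s\nu(y))|\le\tfrac12\,|e+\nu(y)|\,.
\end{equation}
Moreover, $1-\psi(z,e)\ge\frac18|e+\nu(z)|^2$ wherever $\nu$ is defined.
If $Z$ is omitted from~$u$, then $\mathcal V$ becomes
\[
  \mathcal V_0=(1-\cos\theta)\,\beta U(w)^2+\cos\theta\,(F_-(w)+\mathcal I)\,,\qquad
  \mathcal I:=\int_{\tau'}^{w_+}E_-(w-t)J\,\der t\ge c\int_0^{(w_*)_+}E_-\,.
\]
Insert $F_-=\Phi_-+\mu Y+\mu'(w+1)$.
Then $\mathcal V_0$ exceeds the first two terms on the right of~\eqref{offGamma} by at least
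\[
  \mathcal B:=c\,(1-\cos\theta)U(w)^2
  +\cos\theta\Big(\Phi_-(w)+\mathcal I+c\,\mu Y(w)\,|e+\nu|^2\,\mathbf 1_{\{\varphi>-2S\}}\Big)\,.
\]
By Proposition~\ref{Prop.1D}(i), and since $\mu Y\ge1$ for $|w-b|\le1$, we have $\mathcal B\ge c\,\mathcal R$.

It remains to show that $\mathcal V-\mathcal V_0\ge-\mathcal B/2$.
We may assume that $w>0$ and $\varphi(y)>-2S$, for otherwise $Z(\varphi)$ vanishes on the needle.
Put $\zeta(t):=Z(\varphi(y-te))$, so that $|\zeta|\le O^*(\eps)\,e^{w-t}\cut{w-t}$.
The terms of $\mathcal V-\mathcal V_0$ that are quadratic in~$Z$ are $O^*(\eps^2e^{2w})$.
After an integration by parts using~\eqref{profile}, the linear terms become
\[
  2\zeta(0)\big(\beta U(w)-\cos\theta\,U'(w)\big)
  +2\cos\theta\,U'(w-\tau')\,\zeta(\tau')J(\tau')+O^*(\eps^2e^{2w})\,.
\]
By~\eqref{Riccati}, $\beta U(w)-U'(w)=O^*(\eps e^w+e^{-w})$. Hence
\[
  |\mathcal V-\mathcal V_0|\le O^*(\eps)\big(1+\eps e^{2w}+(1-\cos\theta)U(w)^2+\cos\theta\,\mathcal I\big)\,.
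\]
By Proposition~\ref{Prop.1D}(i), this is at most $\mathcal B/2$ unless all of the inequalities
\[
  \cos\theta>\tfrac12\,,\qquad |w-b|<1\,,\qquad |e+\nu(y)|<\tfrac12\,,\qquad w_*<1
\]
hold.
If they do, \eqref{parallel} shows that $\varphi$ increases along the needle at rate at least~$\frac12$,
up to a final value not exceeding~$w_*$.
So $\zeta$ is supported in a final portion of length $2(w_*)_+$, on which $\varphi\le w_*$ and $g\le3$.
A direct estimate then gives $|\mathcal V-\mathcal V_0|\le O^*(\eps)(w_*)_+^3\le\mathcal B/2$.
This proves~\eqref{offGamma}.

We now transfer these bounds to the contact lines.
Put $z(t):=y(\omega)-t\omega$ for $0<t<S$, and
\begin{align*}
  X(\omega):={}&F_+(w)\det r
  +\int_0^S\Big(\kappa\,\mathbf 1_\Omega+\mu\,\psi(\cdot,\nabla g)\,\mathbf 1_{\{g<\sigma\}\setminus\overline\Omega}\Big)(z(t))\,\det(r-t)\,\der t\\
  &+\mu'\sum_{t\,:\,z(t)\in\partial\Omega}\big(g(z(t))+1\big)\det(r-t)\,.
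\end{align*}
The segments $z((0,S))$ are pairwise disjoint and do not meet~$\Gamma$.
They also do not meet the outward half-lines $y(\omega')+s\omega'$, $s>0$.
So almost every point on them outside~$\overline\Omega$ has its foot in~$\Gamma'$.
We combine \eqref{start}--\eqref{offGamma} with \eqref{out}, \eqref{dm}
and the area formula for the boundary crossings, and we add $\kappa|\Omega|$.
The result is
\begin{equation}\label{master}
  (1+\kappa)|\Omega|\ge\int_\Sph X\,\der\omega+Q[u]+c\,\mathcal S\,,\qquad
  \mathcal S:=\int_{\Gamma'}\mathcal R+\int_\Gamma(1-\cos\theta)+\int_\Omega g_-^2\,.
\end{equation}

\medskip\noindent
\fbox{Step 6. The defect of a normal line.}
Fix constants $0<c_0\ll s_0\ll1$ depending only on~$d$.
Let $\Omega'$ be $\Omega$ with the needles of~$\Gamma$ removed.
Almost every normal line meets $\partial\Omega\cap\{\varphi>-S\}$ in finitely many points, all of them transversally.
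For the part $s>-S$ of the normal line through $\xi\in\Sigma$, define
\begin{align*}
  D(\xi):={}&\int\Big(\mathbf 1_{\Omega'}\big(|\nabla g+\nu|^2+\mathbf 1_{\{s>s_0\}}\big)
  +\mathbf 1_{\Omega\cap\{g<-s_0\}}\Big)\,\der s\\
  &+\sum_{\text{crossings in }\Gamma'}\Big(|N+\nu|^2+\cut{w-b}+\mathbf 1_{\{s>s_0\}}\Big)\,.
\end{align*}
Then
\begin{equation}\label{defect}
  \int_\Sigma D\le C\Lambda\,\mathcal S\,.
\end{equation}
Indeed, let $y\in\Gamma'$ and suppose that its closed needle meets $\{\varphi>-S\}$.
By~\eqref{parallel}, $|e+\nu|^2\le C\mathcal R(y)$ along the needle.
If $\varphi>s_0$ somewhere on it, then either $|e+\nu(y)|\ge\frac12$,
or $\varphi$ increases along the needle and $w_*>s_0$.
In both cases $\mathcal R(y)\ge c$.
Needles have length at most $M+1$, so~\eqref{in} bounds the contribution of $\Omega'\cap\{g>-1\}$.
The same observations and the area formula bound the sum over the crossings.
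The remaining terms are controlled by $\int_\Omega g_-^2$.

Call a contact line \emph{good} if $D<c_0$.
Such a line, followed downwards, enters~$\Omega$ at $y(\omega)$, and $g=s$ for $s\ge w_*$.
Below the needle, and for as long as the line stays in~$\Omega$,
\[
  0\le\partial_s(g+s)=1+\nabla g\cdot\nu\le|\nabla g+\nu|^2\,.
\]
Hence, on this first interval,
\begin{equation}\label{path}
  g=\max\{s,\,2w_*-s\}+O(D)\,,
\end{equation}
where the error is bounded both uniformly and in total variation.
As $g\le M$, the line leaves~$\Omega$ at some level $s'>-S$.
The value~$w'$ of~$g$ at the exit point satisfies $(w'-b)^2\le D$, and $s'\le s_0$.
The line does not enter~$\Omega$ again above the level $-S$, because an entry point has $|N+\nu|^2\ge2$.
The two indicator functions under the integral in~$D$ now give $|w_*|\le2s_0$.
By~\eqref{path}, $s'<-5$, and the length $T=w-s'$ of the interval satisfies
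\begin{equation}\label{thickness}
  T=w+w'-2w_*+O(D)\,.
\end{equation}

\medskip\noindent
\fbox{Step 7. A lower bound for $Q[u]$.}
In the shell $A_\eps$, the needles from the two spheres meet at height $w_*=0$.
We show that a mismatch costs energy:
\begin{equation}\label{coupling}
  Q[u]\ge c\,\eps\int_\Sph\cut{w_*}\,\der m-C\eps\Big(\Lambda\mathcal S+\int_\Sph\eta\,\der m\Big)\,.
\end{equation}

For $\xi\in\Sigma$, let $p(\xi)$ be the mean of $g+s$ over the part $-3<s<-2$ of the normal line.
Choose $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$.
Choose also a Lipschitz function~$\chi_1$ that equals the identity on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$.
Put
\[
  v(\xi+s\nu(\xi)):=-\eps\,\chi_1(p(\xi))\,\chi(s)\,.
\]
Since $Q[u-v]\ge0$, we have $Q[u]\ge2Q(u,v)-Q[v]$. We estimate the right-hand side line by line.

Only the lines with $|p|<1$ matter, and on them $g<11$ for $|s|\le4$.
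The points of $\partial\Omega$ in this region lie in~$\Gamma'$ and have $\cut{w-b}=1$.
So the boundary terms are $O(\eps\mathcal S)$.
A line with $D\ge c_0$ contributes $O(\eps)=O(\eps D)$.
Consider next a line with $D<c_0$ that is not a contact line.
It has no crossing with $|s|\le4$, and the segment $|s|\le4$ cannot lie in~$\Omega$,
because of the term $\mathbf 1_{\{s>s_0\}}$.
Hence such a line contributes nothing.

On a good line, the segment $|s|\le4$ lies in~$\Omega$, and $\chi_1(p)=p=2w_*+O(D)$.
The component of $\nabla g$ orthogonal to~$\nu$ vanishes on the needle
and is bounded by $|\nabla g+\nu|$ elsewhere.
Thus $|\nabla p|^2\le CD$.
The tangential derivatives therefore contribute $O(\eps D)$ to $Q(u,v)$,
and the line contributes $O(\eps^2(w_*^2+D))$ to $Q[v]$.
What remains of $Q(u,v)$ is $-\eps p\,\mathcal J$, where
\[
  \mathcal J:=\int\big(\partial_su\,\chi'+u\chi\big)\,j\,\der s\,,\qquad
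  u=W(\rho+s)+U(g)-U(|s|)\,.
\]

The term $W(\rho+s)$ contributes
\[
  \int\chi\,W'(\rho+s)\Big(\frac n{\rho+s}-\tr(r+s-w)^{-1}\Big)j\,\der s=O(\sqrt\eta)\,.
\]
To see this bound, note that the bracket is always $O(\eps)$.
If $\eta$ is small, then $\eps|\varrho-R_2|\le C\sqrt\eta$,
and the near equality in the arithmetic--geometric mean inequality gives $\|\varrho r^{-1}-I\|\le C\sqrt\eta$.

Next, by~\eqref{path} and since $U\in C^{1,1}$ with $U'(0)=0$,
\[
  U(g)-U(|s|)=2w_*\,U'(-s)\,\mathbf 1_{\{s<0\}}+O(w_*^2+D)\qquad\mbox{in }W^{1,1}(-1,1)\,.
\]
Here $U'=\sinh+O(\eps)$ in $C^1[0,1]$,
and $\int_{-1}^0(-\chi'\cosh s-\chi\sinh s)\,\der s=-1$.
Altogether,
\[
  \mathcal J=-2w_*+O\big(w_*^2+\eps|w_*|+D+\sqrt\eta\,\big)\,,
\]
with a constant independent of~$s_0$.
As $|w_*|\le2s_0$ is small, a good line contributes at least $\eps(w_*^2-CD-C\eta)$ to $2Q(u,v)-Q[v]$.
On the other contact lines, $\cut{w_*}\le D/c_0$.
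Integrating over~$\Sigma$ and using~\eqref{defect}, we obtain~\eqref{coupling}.

\medskip\noindent
\fbox{Step 8. The contribution of a contact line.}
We claim that, for almost every~$\omega$,
\begin{equation}\label{line}
  X\ge\mathcal C+\Big(c\,\eta-O^*(\eps^2)\cut{w_*}-C\Lambda^{-2}D\Big)\det r\,.
\end{equation}
Write $J:=J_{H(w)}$.
On $[0,S]$ this function is decreasing and $C\eps$-Lipschitz, and $J=1-o(1)$.
Along the line, $\psi=\frac12\big(1+(\frac{\der}{\der t}g(z(t)))_+\big)$, which lies in $[\frac12,1]$ almost everywhere.
Let $T_0$ be the measure of $\{t\in(0,S):z(t)\in\Omega\}$.

\smallskip
\emph{Case $T_0>\Lambda^4$.}
The line meets~$\Omega$ in at most $1+D/2$ intervals.
On each of them, the integral of $1+\nabla g\cdot\nu$ over the part in~$\Omega'$
is at least the length of that part minus $M+1$.
Hence $D\ge c\Lambda^3$.
Since $\mathcal C\le C\Lambda\det r$ and $X\ge F_+(w)\det r\ge c\,\eta\det r$, the claim follows.

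\smallskip
\emph{Case $T_0\le\Lambda^4$.}
We first show that
\begin{equation}\label{XG}
  X\ge F_+(w)\det r+\varrho^n\,G(H(w),T,w')
\end{equation}
for suitable $T\in[0,\Lambda^4]$ and $w'\in[-1,M]$.
If $g(z(t))<\sigma$ for all $t<S$, then by~\eqref{det} the term with~$\mu$ in~$X$ is at least $3\mu\ell\varrho^n$.
As $G(H(w),a+b,b)\sim\mu\ell$, we may take $T=a+b$ and $w'=b$.

Otherwise, let $t_1$ be the first time at which $g=\sigma$, and let $t_0$ be the last crossing of~$\partial\Omega$ before~$t_1$.
Put $w':=g(z(t_0))$ and $\ell':=\sigma-w'$.
Let $T$ be the time spent in~$\Omega$ before~$t_1$, and put $x:=t_1-T-\ell'$.
Since $t_1-t_0\ge\ell'$, we have $0\le t_0-T\le x$.
The time spent outside~$\Omega$ before~$t_1$ is $\ell'+x$, and $g$ increases by~$\ell'$ on $(t_0,t_1)$.
So the integral of~$\psi$ over this set of times is at least $\ell'+x/2$.
As $\psi\le1$ and $J$ decreases, the integral of $\psi J$ over it is at least
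\[
  \int_{T+x/2}^{T+\ell'+x}J\ \ge\ \int_T^{T+\ell'}J+\frac x4\,.
\]
In the same way, the integral of~$J$ over the time spent in~$\Omega$ is at least $\int_0^TJ-C\eps Tx$,
and $J(t_0)\ge J(T)-C\eps x$.
In~$X$, these two losses amount to $O^*(\eps^2)\,x\varrho^n$, which is less than the gain $\mu x\varrho^n/4$.
With~\eqref{det}, this proves~\eqref{XG}.

By~\eqref{XG}, Proposition~\ref{Prop.1D}(ii) and $F_+(w)\ge1$,
\[
  X\ge\mathcal C+(\det r-\varrho^n)+c\,\varrho^n\cut{w-a}
  -O^*(\eps^2)\big((T-a-b)^2+(w'-b)^2\big)\det r\,.
\]
The second and third terms add up to at least $c\,\eta\det r$. Finally,
\[
  (T-a-b)^2+(w'-b)^2\le O^*(1)\big(\cut{w-a}+\cut{w_*}+D\big)\,.
\]
This is trivial if $D\ge c_0$ or $(T,w')=(a+b,b)$,
and otherwise it follows from~\eqref{thickness}.
Thus~\eqref{line} holds.

\medskip\noindent
\fbox{Step 9. Conclusion.}
Insert \eqref{line}, \eqref{coupling} and~\eqref{defect} into~\eqref{master},
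and recall that $\mathcal C|\Sph|=(1+\kappa)V_\eps$.
For small~$\eps$ all the error terms are absorbed, and we obtain
\[
  (1+\kappa)\big(|\Omega|-V_\eps\big)\ge c\,\mathcal S+c\int_\Sph\eta\,\der m+c\,\eps\int_\Sph\cut{w_*}\,\der m\,.
\]
We assumed $|\Omega|\le V_\eps$, so $|\Omega|=V_\eps$ and all terms on the right vanish.

For almost every~$\omega$, therefore, $w=a$, $r=R_2I$, $w_*=0$ and $D=0$.
By~\eqref{thickness}, the segment $z((0,a+b))$ lies in~$\Omega$.
These segments have total volume~$V_\eps$, so they fill~$\Omega$ up to a null set.
Since $\mathcal S=0$, we also have $w=b$ almost everywhere on~$\Gamma'$ and $\cos\theta=1$ almost everywhere on~$\Gamma$.
By~\eqref{dm}, $w=\varphi=a$ almost everywhere on~$\Gamma$, and $\mathcal H^n(\Gamma)=|\Sph|R_2^n$.

By continuity, $\partial\Omega\cap\{w=a\}$ is a union of components of~$\partial\Omega$.
It agrees with~$\Gamma$ up to a null set, and it is contained in the connected hypersurface $\{\varphi=a\}$.
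Being a non-empty compact hypersurface without boundary, it is the whole of $\{\varphi=a\}$.
The surface area measure of the convex body $\{\varphi\le a\}$ thus has total mass $|\Sph|R_2^n$,
while its absolutely continuous part is $R_2^n\,\der\omega$.
So this body is a ball of radius~$R_2$, and $\Omega$ agrees with a translate of~$A_\eps$ up to a null set.
Both sets are the interiors of their closures, so they coincide.
\qed

\subsection{Proof of Theorem~\ref{Thm.main}}

By Proposition~\ref{Prop.shell}, the function $\eps\mapsto(1-\eps)V_\eps^{1/d}$ is continuous
and tends to infinity as $\eps\to0$.
Hence, if $|\alpha|V^{1/d}$ exceeds a constant~$C_d$,
there is an~$\eps$ in the range of Lemma~\ref{Lem.main} such that
\[
  \beta\,V_\eps^{1/d}=|\alpha|\,V^{1/d}\,.
\]
Put $k:=|\alpha|/\beta$.
By scaling, $\lambda_1^\alpha(\Omega)=k^2\lambda_1^{-\beta}(k\Omega)$.
The shell $k^{-1}A_\eps$ therefore has volume~$V$ and first eigenvalue~$-k^2$.
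Let $|\Omega|=V$ and $\lambda_1^\alpha(\Omega)\ge-k^2$.
Then $\lambda_1^{-\beta}(k\Omega)\ge-1$ and $|k\Omega|=V_\eps$,
so Lemma~\ref{Lem.main} shows that $\Omega$ is a translate of $k^{-1}A_\eps$.
This proves the inequality and the uniqueness.

Now fix~$V$ and let $\alpha\to-\infty$.
Then $\eps\to0$, $k\sim|\alpha|$, and $|\Sph|(n/2\eps)^n\Lambda\sim V|\alpha|^d$.
In particular, $\Lambda\sim(d/n)\log|\alpha|$.
The outer radius of $k^{-1}A_\eps$ is asymptotic to $n/(2\eps|\alpha|)$,
its thickness is $(a+b)/k\sim\Lambda/|\alpha|$,
and $\alpha^2-k^2\sim-2\eps\alpha^2$.
These relations give~\eqref{asymptotics}.
\qed

%--------------%
% BIBLIOGRAPHY %
%--------------%
\end{document}
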